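\documentclass[reqno,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Generic polygonal billiards have non-periodic trajectories that are not dense}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By renormalising billiards close to rational ones, we show that for every $n\ge3$ there is an open dense set of $n$-gons in which every polygon, except for countably many choices of the angles, has a non-periodic trajectory that is not dense. The trajectory is quasi-periodic, and its closure can be made to cover an arbitrarily small part of the table. In particular, Zemlyakov's dichotomy fails for a generic triangle and for a set of triangles of positive measure.
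\end{abstract}

\section{Introduction and results}\label{sec1}

The billiard in a polygon whose angles are rational multiples of $\pi$ unfolds to a linear flow on a compact surface, and is accessible through Teichm\"uller dynamics. For irrational polygons most known results concern either typical trajectories or periodic ones. A Baire generic polygon is ergodic \cite{KMS}, and recent preprints assert the ergodicity of every irrational triangle \cite{OAI} and the existence of a periodic trajectory in every polygon \cite{Fo26}. These results do not tell us whether other kinds of trajectories occur.

Zemlyakov's hypothesis, see \cite{Ga}, says that they do not: a trajectory missing the vertices should be periodic or dense in the table. Galperin \cite{Ga} gave convex counterexamples with four or more sides. His triangular example was refuted by Tokarsky \cite{To}, and the case of triangles was settled by Slipantschuk, Bandtlow and Just \cite{SBJ}. They found an interval of isosceles triangles in which an induced map is a rotation, irrational for all but countably many parameters. Their construction relies on the symmetry of the table. It leaves open whether the hypothesis holds for typical triangles, and to our knowledge no set of triangular counterexamples of positive measure was known. We show that failure of the hypothesis is the generic behaviour, for any number of sides.

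Let $\cP_n$ be the space of simple $n$-gons up to similarity, and let $\Theta(P)$ be the vector of angles of $P$, in units of $\pi$.

\begin{theorem}\label{thm}
Let $n\ge3$ and $\eta>0$. There are an open dense set $\mathcal U\subset\cP_n$ and a countable set $\mathcal A$ with the following property. Every $P\in\mathcal U$ with $\Theta(P)\notin\mathcal A$ has a non-periodic trajectory which misses the vertices and whose closure has area less than $\eta\area(P)$. This trajectory is the image of an orbit of an irrational linear flow on a torus.
\end{theorem}

Since a triangle is determined by its angles, the exceptional set is particularly small for $n=3$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] There is an open dense set of triangles, all but countably many of which have a non-periodic trajectory that is not dense.
\item[(b)] The polygons with such a trajectory have positive Lebesgue measure in every non-empty open subset of $\cP_n$.
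\item[(c)] A Baire generic $n$-gon has infinitely many such trajectories, with closures whose areas are positive and tend to zero.
\end{enumerate}
\end{corollary}

As in \cite{Ga,SBJ}, the trajectories come from an induced rotation, or equivalently from a torus with a slit immersed in the double of the polygon. We look for tori all of whose loops are null-homologous in the complement of the vertices. These survive every small change of the polygon, for the same reason as stable periodic trajectories do \cite{GSV,HS}. The difficulty is to find them, and a rational unfolding is of no direct help, because a closed geodesic on it is never null-homologous there. We therefore perturb a rational polygon and renormalise by the Teichm\"uller flow. The small rotations introduced by the perturbation then turn into shears. The limit is a half-translation surface on which straight lines change slope when they cross a certain cylinder. On one such surface we construct the required torus by hand. The rest of the proof shows that this surface occurs as a limit near each member of a dense set of rational polygons.

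Stability has been used by Hooper \cite{Ho} to produce open sets of polygons with superlinearly many periodic trajectories. Our computation of orbit closures in Lemma \ref{special} adapts the method of Mirzakhani and Wright \cite{MW}, and the surgery we use is the bubbling of a handle from \cite{KZ,La}.

Section \ref{sec2} fixes notation and lists the results we quote. The rational polygons are chosen in Section \ref{sub1} and the model is constructed in Section \ref{sub2}. Sections \ref{sub3} and \ref{sub4} show that the model is a limit of billiards, and Section \ref{sub5} completes the proof.

Some exceptions are unavoidable, since lattice triangles satisfy the hypothesis \cite{Ve89}. We do not know whether $\mathcal U$ can be taken to have full measure. The proof is not effective, as it rests on the work of Eskin, Mirzakhani and Mohammadi \cite{EMM}.

\section{Notation and deformed surfaces}\label{sec2}

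We label the vertices of polygons and exclude angles equal to $\pi$. Then $\cP_n$ is an analytic manifold and $\Theta$ is a submersion into the hyperplane $\sum\theta_i=n-2$. The double $S_P$ of $P$ is a flat sphere with $n$ cone points, and its geodesics project to billiard trajectories.

A \emph{surface} $Y$ is a half-translation surface with singular set $\Sigma$. A point of order $j\ge-1$ has cone angle $(j+2)\pi$, and all orders will be odd. The canonical double cover $X$ is then connected, and period coordinates take values in the anti-invariant absolute cohomology $H^1_-(X;\C)$. We identify strata with their loci of double covers. The surfaces of area one in a connected stratum carry the ergodic Masur--Veech probability measure $\nu$ \cite{Ma,Ve86}. Let $\tilde Y$ be the universal cover of $Y\setminus\Sigma$. An oriented saddle connection $e$ of $\tilde Y$ has a vector $z(e)=x(e)+iy(e)$, and $z(\gamma e)=\pm z(e)$ for deck transformations $\gamma$.

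Cut a surface $Z$ along a segment from a singular point $z_0$ to a regular point $p$. Close each side of the cut to a circle and glue in a flat cylinder $C$. We call $C$ a \emph{handle} on the resulting surface $Y$, and $Z$ its \emph{base}. The point $p$ merges with $z_0$, whose order increases by $4$. The periods of $Z$, the vector of the cut and a vector crossing $C$ are period coordinates at $Y$. Hence $(Y,C)\mapsto Y$ is a local homeomorphism.

Fix a triangulation of $Y$ by saddle connections. A \emph{structure} assigns a vector $w(e)$ to every oriented edge of $\tilde Y$, subject to two conditions. The sides of each triangle form a positively oriented plane triangle, and $w(\gamma e)=A_\gamma w(e)$ for a homomorphism $A$ into an abelian subgroup of $\SL$. The triangles glue to an affine surface, on which straight lines and area are defined. This affine surface does not change if one matrix in $\SL$ is applied to all the vectors. The same definitions apply to the sphere $S_P$, with rotations $A_\gamma$.

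A \emph{slit torus} $T$ is a flat torus cut open along an embedded segment. We say that a structure \emph{contains} $T$ if there is a map from $T$ to it which sends the two ends of the slit, and no other points, to $\Sigma$, and is an area-preserving affine immersion elsewhere. We call $T$ \emph{stable} if all its loops become null-homologous in $Y\setminus\Sigma$. If the slit has vector $\lambda A+\mu B$ in a basis $A,B$ of the lattice, with $\mu\ne0$, we call $\rho=\lambda/\mu$ the \emph{ratio} of $T$.

\begin{lemma}\label{persist}
A stable slit torus persists in all nearby structures. Its area and ratio vary continuously, and for doubles of polygons they are analytic functions of the polygon.
\end{lemma}

\begin{proof}
Divide $T$ into four triangles with vertices at the ends of the slit. Each side is either an edge of the given triangulation, or crosses finitely many edges, whose endpoints lie strictly on opposite sides of it. This is an open condition, so the sides persist. The three sides of a triangle still bound an immersed disc without singular points, which develops onto a plane triangle.

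Glue the four new triangles as before. Since $T$ is stable and the image of $A$ is abelian, the gluings are translations. The two boundary edges therefore have the same vector. Identifying them gives a translation surface of genus one, which is a flat torus. Its periods and the slit vector are fixed sums of vectors $w(e)$, and the last assertion follows.
\end{proof}

A \emph{deformation} of $Y$ is a function
\[
v(e)=\int_e(\varphi\,dx+\psi\,dy)
\]
on the saddle connections of $\tilde Y$. Here the form is closed, $\psi\circ\gamma=\psi$, and $\varphi\circ\gamma=\varphi+\chi(\gamma)$ for a class $\chi\in H^1(Y\setminus\Sigma;\R)$. Given a triangulation, $\varphi$ and $\psi$ can be chosen constant on the triangles, in a unique way. We identify deformations which differ by a multiple of $x$. As long as the triangles remain positively oriented, the vectors $z(e)+itv(e)$ define a structure $Y+tv$, with
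\[
A_\gamma(x,y)=\pm(x,\,y+t\chi(\gamma)x).
\]
Convergence of pairs $(Y,v)$ means convergence of $z(e)$ and $v(e)$ for every $e$, for suitable markings and representatives. The group $\mathcal B$ of maps $(x,y)\mapsto(ax,cx+y/a)$ acts on pairs, replacing $v$ by $v/a$.

Let $C$ be a vertical handle with a co-orientation. Let $\varphi_C$ be the continuous function on $\tilde Y$ which is locally constant outside the lifts of $C$ and increases by $1$ across each of them, linearly in $x$. We put $v_C=\int\varphi_C\,dx$. Take a triangulation which includes the boundary of $C$. Its triangles outside $C$ are sheared in $Y+tv_C$, and those inside have a vertical side. So all of them keep their area, and $Y+tv_C$ is defined for every $t$. In the coordinates of $Y$, its straight lines are straight outside $C$, and their slope changes by $\pm t$ across $C$, according to the direction of crossing.

We shall use the following results, in which $G_u(x,y)=(e^{-u}x,e^uy)$.

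\begin{itemize}
\item[(F1)] \cite{EMM} Every closed $\mathrm{GL}_2^+(\R)$-invariant subset of a stratum is a finite union of affine invariant submanifolds. There are only countably many such submanifolds.
\item[(F2)] \cite[Theorem 1.5]{Wr}, \cite[Theorems 1.3 and 1.6]{Fi} Let $V$ be the image in $H^1(X;\C)$ of the tangent bundle of an affine invariant submanifold. Its field of definition $K$ is a real number field. The Galois conjugates $V_\sigma$, indexed by the embeddings $\sigma$ of $K$, are flat and form a direct sum. They respect the Hodge decomposition and are mutually orthogonal for the cup product.
\item[(F3)] \cite[Theorem 1.1]{CE} If $Y$ has dense orbit in its stratum, then after almost any rotation the path $G_uY$, $u\ge0$, is equidistributed for $\nu$.
\item[(F4)] \cite[Section 2]{Fo02} There is a continuous function $0\le\Lambda<1$ on the stratum which bounds the logarithmic derivative, along $G_u$, of the Hodge norm of every class in $H^1(X;\R)$ orthogonal to $dx$ and $dy$.
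\item[(F5)] \cite{KMS} On any translation surface the flow in almost every direction is uniquely ergodic.
\item[(F6)] \cite{La} A stratum of genus at least $5$ with only odd orders is connected, unless there are exactly four orders and they form two equal pairs.
\end{itemize}

\section{Proof of results}\label{sec3}

We first select a dense set of rational polygons whose unfoldings have dense orbits. In each of the corresponding strata we find a handle $C$ on a surface $Y$ such that $Y+tv_C$ contains a stable slit torus. We then show that $Y+tv_C$ is a limit of renormalised billiards. This takes two steps: one produces limits with $\chi\neq0$, and the other turns such a limit into the required one.

\subsection{Special polygons}\label{sub1}

Let $k\ge8$ be a power of two and let $P$ have angles $\pi a_i/k$. Suppose that all $a_i$ are odd, except that $a_n\equiv2\pmod4$ if $n$ is odd. The unfolding $X$ of $P$ is a cyclic cover of $S_P$ of degree $k$. It is the canonical double cover of a surface $Q$, which covers $S_P$ with degree $k/2$. An odd $a_i$ gives one singular point of $Q$, of order $a_i-2$. An even $a_n$ gives two, of order $a_n/2-2$. So $Q$ has an even number $N\ge4$ of singular points, all of odd order. We call $P$ \emph{special} if the following two conditions hold.

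\begin{itemize}
\item[(S1)] All orders are at least $7$, and one of them differs from each of the others by more than $4$. Exactly $N/2+2$ of them are congruent to $-1$ modulo $4$.
\item[(S2)] The orbit of $Q$ is dense in its stratum $\cQ$.
\end{itemize}
By (S1) and (F6), the stratum $\cQ$ is connected, and so is any stratum obtained from it by lowering one order by $4$.

\begin{lemma}\label{special}
Special polygons are dense in $\cP_n$.
\end{lemma}

\begin{proof}
Let $U\subset\cP_n$ be open and non-empty. Choose a large $q\equiv2\pmod4$ and integers $d_i$ with $(d_i/q)_i\in\Theta(U)$. On a non-empty open subset of $\Theta(U)$ we have
\begin{equation}\label{near}
|q\theta_i-d_i|<\theta_i\qquad(1\le i\le n).
\end{equation}
To obtain the congruences in (S1), take $N/2-2$ of the odd $a_i$ congruent to $3$ and the other odd ones congruent to $1$ modulo $4$, and take $a_n\equiv2\pmod8$ if $n$ is odd. Then $\sum a_i\equiv0\pmod4$, which is compatible with $\sum a_i=(n-2)k$. For large $k$ we can therefore find $\theta=(a_i/k)_i\in\Theta(U)$ satisfying (S1) and \eqref{near}.

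Suppose that no polygon in $U$ with these angles satisfies (S2). By (F1) and Baire's theorem, one branch of a proper affine invariant submanifold $\mathcal M\subset\cQ$ contains the unfoldings for an open set of side lengths. Fix one of them. By the Schwarz--Christoffel formula it has the form
\[
X:\ w^k=\prod_i(\zeta-\zeta_i)^{a_i},\qquad \omega=\frac{w\,d\zeta}{\prod_i(\zeta-\zeta_i)} .
\]
Put $\xi=e^{2\pi i/k}$, and let $E_a\subset H^1(X;\C)$ be the $\xi^a$-eigenspace of $w\mapsto\xi w$. Then $H^1_-(X;\C)$ is the sum of the $E_a$ with $a$ odd. As $k$ is a power of two, these are precisely the Galois conjugates of $E_1$.

The space $E_1$ has dimension $n-2$. The periods of $\omega$ depend linearly on the side lengths, which range over an open subset of a real subspace of $\R^n$ of dimension $n-2$. The complex extension of this linear map is injective, since the periods include fixed non-zero multiples of all the lengths. Hence the tangent space $V$ of $\mathcal M$ contains $E_1$.

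An automorphism of $\C$ fixing $\xi$ preserves $E_1$, so by (F2) it fixes the field $K$. Thus $K\subset\Q(\xi)$. If $K=\Q$, then $V$ contains all conjugates of $E_1$, and $\mathcal M$ is not proper. Otherwise $K$ contains $\sqrt2$, as does every real subfield of $\Q(\xi)$ other than $\Q$. Put
\[
f=\frac{w^q}{\prod_i(\zeta-\zeta_i)^{d_i}},\qquad \omega_+=f\omega\in E_{1+q},\qquad\omega_-=\omega/f\in E_{1-q}.
\]
By \eqref{near} and $\sum d_i=q(n-2)$, both forms are holomorphic. The numbers $1\pm q$ are congruent to $3$ and $7$ modulo $8$, in some order, so the corresponding automorphisms differ on $\sqrt2$. Hence $\omega_+\in V_\sigma$ and $\omega_-\in V_{\sigma'}$ with $\sigma\ne\sigma'$.

Extend $\omega_+$ along the Teichm\"uller flow to a smooth family of holomorphic forms in $V_\sigma$. Its derivative lies in $V_\sigma$, and so has zero cup product with $\omega_-$. But by the Ahlfors--Rauch formula this cup product is a non-zero multiple of
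\[
\int_X\omega_+\omega_-\,\frac{\bar\omega}{\omega}=\int_X\omega\wedge\bar\omega\ne0 .
\]
This contradiction proves the lemma.
\end{proof}

Until the end of Section \ref{sub4} we fix a special polygon $P_0$, with surface $Q$ of area one and stratum $\cQ$.

\subsection{A model containing a stable slit torus}\label{sub2}

The model consists of two reflectors with a prism between them. A beam is split by the prism, reflected, and rejoined on its way back. It then passes each reflector in the opposite sense, which cancels its homology class.

\begin{proposition}\label{model}
Let $\eta'>0$. There is a surface $Y_0\in\cQ$ with a vertical handle $C_0$ such that, for $t$ in some interval, $Y_0+tv_{C_0}$ contains a continuous family of stable slit tori. Their areas are less than $\eta'\area(Y_0)$, and their ratio is not constant.
\end{proposition}

\begin{proof}
Let $H$ be large and $\delta,h$ small. We normalise the area only at the end.

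\emph{The surface.} Take two broken lines which are invariant under translation by $(8,64)$, one about $H$ above the other. The region between them, divided by this translation, is an annulus. From left to right, one period of each line consists of the edges
\[
r,\ b,\ l,\ b\quad\text{(upper line)},\qquad r,\ f,\ b',\ f',\ l,\ b'\quad\text{(lower line)}.
\]
The edges $r$ and $l$ have vector $(\delta,32)$. The others are horizontal, with lengths
\[
|b|=4-\delta,\qquad |b'|=1-\delta,\qquad |f|=\delta,\qquad |f'|=6-\delta .
\]
Place the midpoints of the upper edges $r,l$ at $x=0,4$. Place those of the lower edges $r,f',l$ at $x=4,0,3$ modulo $8$.

Glue the two copies of $r$, and of $l$, by translations. Glue the two copies of $b$, and of $b'$, by half-turns. Fold $f'$ at its midpoint $z_0$. Fold $f$ onto a planar tree with $N/2-2$ trivalent vertices and $N/2-1$ free ends. The resulting surface has two points of order $3$, at the ends of $b$, together with $N/2$ poles and $N/2-2$ simple zeros. By (S1) we can attach tiny handles at these points so that the orders become those of $\cQ$, except that the order at $z_0$ falls short by $4$. Call this surface $Z$. The tiny handles will be disjoint from everything constructed below.

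Cut $Z$ along the vertical segment which starts at $z_0$, crosses $r$ and $l$ at their midpoints, and ends at the point $p$ lying $29$ below $b$ at $x=3$. Insert a handle $C_0$ of width $h$. Choose its twist so that a horizontal line crossing it from left to right is raised by $32$. Choose its co-orientation so that such a crossing adds $t$ to the slope in $Y_0+tv_{C_0}$. This defines $Y_0$.

\emph{The motion near $b$.} The twist cancels the rise of $r$ and of $l$. So a horizontal line which runs under one copy of $b$ and passes $r$ or $l$ continues at the same depth under the other copy. The two strips of depth $100$ under the copies of $b$ fit together. Up to $O(\delta)$ they form the rectangle
\[
-1<x<3,\qquad |y+29|<100 .
\]
In this chart $b$ lies on the line $y=-29$, the point $p$ is the origin, and the last piece of the cut is the positive $y$-axis. In the limit $\delta=h=0$, a line with height $y$ and slope $m$ obeys three rules.
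\begin{itemize}
\item At $x=3$ it turns back, with height $-58-y$. Its slope becomes $m-t$ if $y>-29$, and $m+t$ if $y<-29$.
\item At $x=-1$ it turns back, with height $-58-y$. Its slope becomes $m+t$ if $y>-29$, and $m-t$ if $y<-29$.
\item At $x=0$ nothing happens if $y<0$. A line moving right with $y>0$ undergoes $(y,m)\mapsto(y+32,m-t)$. A line moving left with $y>32$ undergoes the inverse map.
\end{itemize}

Let $t=16$. Start just to the left of $x=0$, moving right with slope $1$ at height $y\in[-16,16]$. The successive heights are as follows.
\[
\begin{array}{l|cc}
 & -16\le y\le0 & 0\le y\le16\\ \hline
\text{leaving }x=0 & y & y+32\\
\text{reaching }x=3 & y+3 & y-13\\
\text{reaching }x=0 & -16-y & 48-y\\
\text{leaving }x=0 & -16-y & 16-y
\end{array}
\]
Both beams now move left with slope $-15$, at a height $y'\in[-16,16]$. They reach $x=-1,0,3,0,-1,0$ in turn, at the heights
\[
y'+15,\quad -72-y',\quad -69-y',\quad y'-40,\quad y'-57,\quad -y',
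\]
and they end with slope $1$. At $x=3$ and at $x=-1$ the first passage is above $b$ and the second is below $b$. Every inequality in the rules holds with a margin, except that the edges of the two beams touch $p$ in the first and last rows of the table.

For $t$ near $16$ and initial slope $m$ near $1$, the same itineraries give $y'=-\alpha-y$ for the lower beam and $y'=\beta-y$ for the upper one, where
\[
\alpha=58+6m-3t,\qquad\beta=9t-6m-122 .
\]
The final height is $10m+3t-58-y'$, and the final slope is $m$. Choose $m$ so that $10m+3t-58=\beta-\alpha$, that is, $22m=9t-122$. The return map on $[-\alpha,\beta]$ is then the rotation
\[
y\mapsto y+\beta\quad(y<0),\qquad y\mapsto y-\alpha\quad(y>0).
\]

\emph{The torus.} The two lines issuing from $p$, one at the edge of each beam, return at the heights $\beta$ and $-\alpha$. They then run into $p$, where the beams rejoin. Hence the suspension of the rotation, cut along this orbit segment, is a slit torus $T$ contained in the structure. Its ratio is
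\[
\rho=\frac\alpha\beta=\frac{13-m}{12m},
\]
which is not constant in $t$.

For small positive $\delta$ and $h$ the rules for the slopes are unchanged. The rules for the heights change by affine functions of $m$ and $t$ with coefficients $O(\delta+h)$, and the thresholds move by $O(\delta+h)$. So the margins persist, the linear equation for $m$ remains solvable, and $\rho$ remains non-constant. The area of $T$ is close to $32\cdot16$, which is less than $\eta'\area(Y_0)$ if $H$ is large.

It remains to check stability. The rectangle cut along the positive $y$-axis is simply connected. The loops of $T$ lie in its union with three bands, corresponding to the three rules. The two itineraries generate the homology of $T$. Each of them traverses the band at $x=3$ once in either direction, and likewise the band at $x=-1$. The lower one avoids the band at $x=0$, and the upper one traverses it once in either direction. Both are therefore null-homologous.
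\end{proof}

\subsection{Limits of nearly rational billiards}\label{sub3}

Let $P_\eps$ be an analytic curve through $P_0$ with $\frac{d}{d\eps}\Theta(P_\eps)\ne0$ at $\eps=0$. Triangulate $P_0$ by diagonals and identify it with $P_\eps$ by the corresponding piecewise affine map. Pulling back the metric of $S_{P_\eps}$ gives a flat cone metric $Q_\eps$ on $Q$. Fix its developing map on a base triangle of $\tilde Q$, analytically in $\eps$. For a path $e$ between singular points, let $z_\eps(e)$ be the vector joining the developed endpoints.

We call $(Y,v)$ a \emph{limit pair} if there are numbers $\eps_j\to0$, homeomorphisms $f_j:(Y,\Sigma)\to(Q,\Sigma)$ with chosen lifts, and matrices $g_j(t)\in\SL$ with the following property. For every saddle connection $e$ of $\tilde Y$, the path $f_je$ is homotopic to a saddle connection of $\tilde Q$ for large $j$, and
\begin{equation}\label{limit}
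g_j(t)\,z_{t\eps_j}(f_je)\longrightarrow z(e)+itv(e)
\end{equation}
uniformly for bounded $t$. This does not depend on the representative of $v$. The set of limit pairs is invariant under $\mathcal B$ and under scaling of $v$. By a diagonal argument it is also closed.

A limit pair with $\chi=0$ would be useless, because its structures $Y+tv$ are again half-translation surfaces. The next lemma provides enough limit pairs of the other kind.

\begin{lemma}\label{tight}
The surfaces $Y\in\cQ$ which belong to a limit pair with $\chi\ne0$ contain a set of positive measure.
\end{lemma}

\begin{proof}
By (S2) and (F3) we may rotate $Q$ so that $Y_u=G_uQ$ is equidistributed. Put
\[
v_0(e)=\frac{d}{d\eps}\Big|_{\eps=0}\operatorname{Im}z_\eps(e),\qquad v_u=e^{-u}v_0 .
\]
Then $v_u$ is a deformation of $Y_u$. Its class $\chi$ is independent of $u$ and is the derivative of the rotational holonomy of $Q_\eps$. Since some angle of $P_\eps$ has non-zero derivative, $\chi$ is non-zero on a loop around some singular point.

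\emph{Step 1: growth estimates.} Write $2\kappa=\int(1-\Lambda)\,d\nu>0$, and choose a compact set $\cK$ whose interior has measure greater than $1-\kappa/16$. Cover $\cK$ by finitely many charts, each with a uniformly non-degenerate triangulation. Let $\|v\|$ be the largest of the values of $|\psi|$ and of the absolute jumps of $\varphi$ across edges. Let $|\chi|$ be the largest absolute value of $\chi$ on a fixed set of generators in the chart. Other choices change these norms by bounded factors.

The value of $\chi$ around a singular point is a sum of boundedly many jumps. Hence
\begin{equation}\label{below}
\|v_u\|\ge\text{const}>0\qquad\text{whenever }Y_u\in\cK .
\end{equation}
There is a constant $c_0$, depending only on $\cK$, with the following two properties. If $Y,G_sY\in\cK$ with $s\ge0$, and $v$ is any deformation of $Y$, then
\begin{align}
\|e^{-s}v\|_{G_sY}&\le c_0e^{s}\|v\|_Y,\label{crude}\\
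\|e^{-s}v\|_{G_sY}&\le c_0\exp\Big(-\int_0^s(1-\Lambda(G_uY))\,du\Big)\|v\|_Y\quad\text{if }\chi=0.\label{gap}
\end{align}
For \eqref{crude}, observe that two adjacent triangles of $G_sY$ have diameter $O(e^s)$ in $Y$. The function $\varphi$ oscillates by $O(e^s)\|v\|$ on them. After a constant is subtracted from $\varphi$, the values of $v$ on their sides are $O(e^{2s})\|v\|$. For \eqref{gap}, observe that a deformation with $\chi=0$ is an element of $H^1_-(X;\R)$ modulo $dx$. On $\cK$ our norm is comparable to the quotient Hodge norm. The class $dy$ is contracted, and (F4) applies to the classes orthogonal to $dx$ and $dy$.

By compactness we may enlarge $c_0$, still depending only on $\cK$, so that the following holds. For each $s_*$ there is $\delta_0>0$ such that \eqref{gap} is valid whenever $s\le2s_*$ and $|\chi|\le\delta_0\|v\|$.

\emph{Step 2: the class $\chi$ is often large.} Fix $s_*\ge\max(1,4\kappa^{-1}\log c_0)$. Let $u_0$ be the first visit of $Y_u$ to $\cK$, and let $u_{i+1}$ be the first visit at or after $u_i+s_*$. Call the block $[u_i,u_{i+1}]$ \emph{long} if its length exceeds $2s_*$. Call it \emph{good} if it is not long and $|\chi|>\delta_0\|v_{u_i}\|$ at $Y_{u_i}$.

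A long block spends at least half of its time outside $\cK$. For large $u=u_i$, the long blocks before $u$ therefore have total length at most $\kappa u/8$. We also have $\int_0^u(1-\Lambda)\ge\kappa u$. Apply \eqref{crude} to the long and the good blocks, in the form $e^s\le\exp(2s-\int(1-\Lambda))$, and apply \eqref{gap} to the others. If $M(u)$ is the number of good blocks before $u$, we obtain
\[
\log\|v_u\|\le\frac{u}{s_*}\log c_0+\frac{\kappa u}4+4s_*M(u)-\kappa u+O(1).
\]
Together with \eqref{below} this gives $M(u)\ge\kappa u/(8s_*)-O(1)$.

The first units of time of the good blocks thus form a set of positive upper density. At these times the normalised pairs $(Y_u,v_u)$ lie in a compact set of pairs with $\chi\ne0$. Let $F$ be the compact set of accumulation points of $Y_u$ as $u\to\infty$ through these times. By equidistribution, the measure of every neighbourhood of $F$ is at least that density. So $\nu(F)>0$.

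\emph{Step 3: passing to the limit.} Let $Y\in F$. Enlarge $\cK$ to contain the surfaces just considered, which does not affect \eqref{below}. Along a sequence of times $u\to\infty$ we have $(Y_u,v_u/\|v_u\|)\to(Y,v)$, with $\chi\ne0$. We claim that this is a limit pair. Put $L=e^u$ and
\[
\eps=\frac{t}{L^{2}\|v_u\|}=O(L^{-2}).
\]
A fixed saddle connection of $\tilde Y$ corresponds to a segment $e$ in $\tilde Q$ with $x(e)=O(L)$ and $y(e)=O(L^{-1})$. For a suitable choice of lifts, these segments lie within $O(L)$ triangles of the base triangle.

On each triangle in this range, the developing map of $Q_\eps$ has derivative $e^{i\vartheta(\eps)}A(\eps)$. Here $A(\eps)=I+\eps A'+O(\eps^2)$ comes from a finite list. The angle $\vartheta$ is a sum of $O(L)$ functions from a finite list, each vanishing at $0$. Thus $\vartheta(\eps)=\eps\vartheta'+O(L\eps^2)$ with $\vartheta'=O(L)$, and the derivative equals
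\[
I+\eps(i\vartheta'+A')-\tfrac12(\eps\vartheta')^2I+O(L^{-3}).
\]
Integrating along $e$ gives
\[
z_\eps(e)=x(e)+O(L^{-1})+i\big(y(e)+\eps v_0(e)+O(L^{-2})\big),
\]
and therefore
\[
G_uz_\eps(e)=\frac{x(e)}L+O(L^{-2})+i\Big(Ly(e)+\frac{t\,v_u(e)}{\|v_u\|}+O(L^{-1})\Big).
\]
Since $v_u(e)=O(L)$, the convergent representative of $v_u/\|v_u\|$ is obtained by subtracting $O(L)$ times the horizontal period on $Y_u$. This is achieved by a shear of size $O(L)$, which adds an error $O(L^{-1})$. Composing $G_u$ with this shear yields \eqref{limit}.
\end{proof}

\subsection{The model is a limit}\label{sub4}

Lemma \ref{tight} gives no control over $v$ beyond $\chi\neq0$. We shall gain control by twisting many times in a handle on whose core $\chi$ does not vanish. The next lemma shows that such a handle exists. Let $(Y_0,C_0)$ and its base $Z$ be as in Proposition \ref{model}.

\begin{lemma}\label{span}
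Let $\cW$ be an $\SL$-invariant open set of surfaces with a handle, containing $(Y_0,C_0)$. If $Y\in\cQ$ has dense orbit, then the cores of the handles $C$ with $(Y,C)\in\cW$ span $H_1(Y\setminus\Sigma;\R)$.
\end{lemma}

\begin{proof}
We work in connected components of strata of marked surfaces, on which homology is constant. A \emph{core class} is the class of the core of a cylinder on some surface of the component.

Let $Y'$ be obtained from any base $Z'$ by attaching a handle. Then $H_1(Y'\setminus\Sigma)$ is the sum of $H_1(Z'\setminus\Sigma)$ and a plane orthogonal to it for the intersection form. This plane is spanned by the core $c$ of the handle and by a loop $d$ which goes around the free end of the cut and crosses the handle once. We first observe:
\begin{itemize}
\item[$(*)$] If $\gamma$ is a core class for $Z'$, then $\gamma$ is a core class for $Y'$. So is one of the classes $\pm\gamma+d$, up to a multiple of $c$.
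\end{itemize}
Indeed, shrink the cut and carry it along a path to a base on which $\gamma$ is the core of a cylinder. Turn it slightly so that its separatrix is dense, and lengthen it until it just enters the cylinder. Choose the twist so that lines parallel to the cylinder cross the handle without displacement. The leaves of the cylinder which miss the cut, and those which meet it, are then closed and have the stated classes.

Next we show that the core classes for $Z$ span. Consider the stratum of spheres with $N/2+2$ poles and $N/2-2$ simple zeros. Its homology is generated by loops around the singular points. Folding the two ends of a cylinder onto trees gives a core enclosing two poles and, if $N\ge6$, a core enclosing three poles and a zero. Loops in this stratum realise all permutations of points of equal order. Hence the core classes span. By $(*)$ this property is preserved when a handle is attached. By (S1), attaching handles leads to the stratum of $Z$, which is connected.

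Now let $\cS(Y)$ be the span in the statement, for any marked $Y$. It is invariant under $\SL$, and $\cS(Y')\supset\cS(Y)$ for $Y'$ near $Y$. The surfaces where its dimension is not maximal form a proper closed invariant subset of $\cQ$. By (F1) this subset has real codimension at least two. So on its complement, which includes all dense orbits, $\cS(Y)$ is a fixed subspace $\cS$. This subspace contains the core $c$ of $C_0$.

The subspace $\cS$ is invariant under mapping classes which preserve the component. These include the Dehn twist in the core of any cylinder. Consequently, a core class which intersects an element of $\cS$ non-trivially belongs to $\cS$.

Choose core classes $\gamma_i$ for $Z$ which span $H_1(Z\setminus\Sigma;\R)$. By $(*)$, and since $d$ intersects $c$, we have $\pm\gamma_i+d\in\cS$ for every $i$, with a suitable sign. As $Z$ has positive genus, two of the $\gamma_i$, say $\gamma_1$ and $\gamma_2$, intersect non-trivially. Then $\gamma_2\in\cS$. It follows that $d\in\cS$, and hence that all $\gamma_i\in\cS$.
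\end{proof}

\begin{proposition}\label{islimit}
The pair $(Y_0,v_{C_0})$ is a limit pair.
\end{proposition}

\begin{proof}
Call a surface with a handle $(Y,C)$ \emph{typical} if it has three properties.
\begin{itemize}
\item[(i)] The handle is not vertical.
\item[(ii)] On the double cover of the base, the flow in the direction of the cut is uniquely ergodic and has no saddle connection.
\item[(iii)] The pair $(Y,C)$ is recurrent in both time directions under the unipotent subgroup fixing the direction of $C$.
\end{itemize}
Almost every $(Y,C)$ is typical. For (ii) this follows from (F5). For (iii), rotate $C$ to be horizontal and fix its circumference and height. The horocycle flow then preserves a finite measure. This is the product of Lebesgue measure on the twists and the Masur--Veech measure on bases with a marked horizontal separatrix. So Poincar\'e's recurrence theorem applies. A surface has only countably many handles, and hence on almost every $Y$ all of them are typical.

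Let $\mathcal O$ be a small neighbourhood of $(Y_0,C_0)$, and put $\cW=\SL\mathcal O$. By Lemma \ref{tight} there is a limit pair $(Y,v)$ with $\chi\ne0$, such that $Y$ has dense orbit and all its handles are typical. By Lemma \ref{span} there is a handle $C$, with core $c$, such that $(Y,C)\in\cW$ and $\chi(c)\ne0$. After applying a shear in $\mathcal B$ we may assume that $C$ is horizontal. Let $J(x,y)=(y,-x)$. We claim that $(JY,v_C)$ is a limit pair.

Let $U_s(x,y)=(x+sy,y)$. By (iii), $U_s(Y,C)\to(Y,C)$ along a sequence $s\to\infty$. The maps
\[
B_s=U_{1/s}JU_s:\ (x,y)\mapsto(x',y')=(-x/s,\,-x-sy)
\]
belong to $\mathcal B$, and $B_s(Y,C)\to(JY,C)$. Take a triangulation of $JY$ which includes the boundary of $C$. It persists on $B_sY$. Seen in $Y$, its triangles have horizontal extent $O(s)$ and vertical extent $O(1)$. Write $v=\int(\varphi\,dx+\psi\,dy)$ using a fixed triangulation of $Y$, also including the boundary of $C$. We estimate $\varphi$ on the long triangles.

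Consider first a segment in a long triangle outside $C$. It lies in the base and does not cross the cut. If its length is $o(s)$, then $\varphi$ changes by $o(s)$ along it. Otherwise its slope tends to zero. Lift it to the double cover of the base. Every limit of the normalised length measures is invariant under the horizontal flow, and so is the area measure by (ii). Hence the two lifts of any fixed edge are crossed equally often, up to $o(s)$. These crossings contribute opposite jumps to $\varphi$. So again $\varphi$ changes by $o(s)$.

On a lift of $C$, with circumference $\ell$ and with $c$ oriented by increasing $x$, we have
\[
\varphi=\frac{\chi(c)}{\ell}\,x+\text{const}+O(1)=-\frac{s\chi(c)}{\ell}\,x'+\text{const}+O(1).
\]
The jumps across the boundary of $C$ are bounded. After one constant is subtracted, $\varphi/s$ therefore converges on every triangle to a fixed non-zero multiple of $\varphi_C$. For each edge $e$ we have
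\[
v(e)=\int_e\varphi\,dx+O(1)=-s^2\int_e\frac\varphi s\,dx'+O(1).
\]
Thus the limit pairs $(B_sY,v/s^2)$ converge to $JY$ with a non-zero multiple of $v_C$. This proves the claim.

Finally, some element of $\SL$ moves $(JY,C)$ into $\mathcal O$. After composing it with a small rotation we may assume that it keeps $C$ vertical, so that it belongs to $\mathcal B$. It then takes $v_C$ to a multiple of the deformation associated with the image handle. Letting $\mathcal O$ shrink, we obtain limit pairs converging to $(Y_0,v_{C_0})$.
\end{proof}

\subsection{Proof of the theorem and its corollary}\label{sub5}

The results so far combine to give the following statement about billiards.

\begin{proposition}\label{curve}
Let $\eta>0$, and let $P_\eps$ be an analytic curve through a special polygon $P_0$, along which $\Theta$ has non-zero derivative at $0$. There are intervals of $\eps$, arbitrarily close to $0$, on which $S_{P_\eps}$ contains a continuous family of stable slit tori with area less than $\eta\area(P_\eps)$ and with non-constant ratio.
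\end{proposition}

\begin{proof}
Apply Proposition \ref{model} with $\eta'=\eta/(2k)$, on a compact interval $[t_1,t_2]$ of positive $t$. Fix a triangulation of $Y_0$ which includes the boundary of $C_0$. Its triangles have constant area in $Y_0+tv_{C_0}$. By Proposition \ref{islimit} and \eqref{limit}, for large $j$ the vectors $z_{t\eps_j}(f_je)$ form positively oriented triangles for all $t\in[0,t_2]$.

Consider the set of $t\in[0,t_2]$ for which the image of the triangulation under $f_j$ is realised by saddle connections of $Q_{t\eps_j}$. It contains $0$. It is open because saddle connections persist, and closed because the triangles do not degenerate. So it is the whole interval. As an affine surface, $Q_{t\eps_j}$ is therefore the structure with vectors $g_j(t)z_{t\eps_j}(f_je)$.

These structures converge to $Y_0+tv_{C_0}$, uniformly in $t$. By Lemma \ref{persist}, for large $j$ and $t\in[t_1,t_2]$ they contain stable slit tori whose areas and ratios are close to those of the model. In particular the ratio is not constant. Projection to $S_{P_\eps}$ preserves stability, and $\area(Q_\eps)=k\area(P_\eps)$.
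\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $U\subset\cP_n$ be open and non-empty. Suppose that the doubles of the polygons in $U$ contain $j\ge0$ continuous families of stable slit tori of area less than $\eta\area(P)$. Suppose also that their ratios $\rho_1,\dots,\rho_j$ have independent differentials throughout $U$.

Assume that at some point $d\Theta$ does not vanish on $\bigcap_i\ker d\rho_i$. This is an open condition, so by Lemma \ref{special} it holds at a special polygon $P_0\in U$. Choose an analytic curve through $P_0$ on which all $\rho_i$ are constant and along which $\Theta$ has non-zero derivative. Proposition \ref{curve} and Lemma \ref{persist} give a further torus, whose ratio $\rho_{j+1}$ has non-zero derivative along the curve at some point of $U$. Near this point $d\rho_1,\dots,d\rho_{j+1}$ are independent. Replace $U$ by a neighbourhood of the point, and repeat.

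Starting from $j=0$, the process stops after at most $\dim\cP_n$ steps. Shrinking $U$ once more, we then have
\[
\Theta=\Phi(\rho_1,\dots,\rho_j)\quad\text{on }U
\]
for some function $\Phi$. If $P\in U$ and $\Theta(P)$ is not in the countable set $\Phi(\Q^j)$, then some $\rho_i(P)$ is irrational.

Let $T$ be the corresponding torus. A line in $T$ which is parallel to the slit and does not contain it never meets the slit, and is dense in $T$. It projects to a billiard trajectory missing the vertices, whose closure is the image of $T$ in $P$. This image has non-empty interior, so the trajectory is not periodic. Its area is at most $\area(T)<\eta\area(P)$.

Apply the construction inside each member of a countable base of $\cP_n$. Let $\mathcal U$ be the union of the resulting open sets, and let $\mathcal A$ be the union of the resulting countable sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
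For (a), take $n=3$ and $\eta=1$. Since $\Theta$ is a submersion, each of its fibres is closed, nowhere dense and of measure zero. This gives (b). For (c), intersect the residual sets $\mathcal U\setminus\Theta^{-1}(\mathcal A)$ obtained for $\eta=1,\frac12,\frac13,\dots$.
\end{proof}

\end{document}
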